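\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\W}{W_2}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{d_n}}

\begin{document}

\title{\Large LOGARITHMIC SOBOLEV INEQUALITIES AND LIPSCHITZ IMAGES OF PRODUCT MEASURES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Lipschitz image of a standard Gaussian measure satisfies a logarithmic Sobolev inequality. We prove an approximate converse. A measure on $\R^n$ which satisfies that inequality with the Gaussian constant lies within Wasserstein distance $\eps\sqrt n$ of an $L$-Lipschitz image of a Gaussian, where $L$ depends on $\eps$ alone. No convexity or smoothness is assumed. If the inequality holds only with a defect $\Sigma$, and the measure lives in a ball of radius $\sqrt n$, then it is close to an average of $\e^{\Sigma+\eps n}$ such images. This exponent is the right one.

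Over a fixed finite alphabet, this characterizes the measures that can be approximated by almost Lipschitz functions of fair coin tosses. In his proof of the weak Pinsker property, Austin asked whether concentration of measure already forces a measure to be close to a Lipschitz image of a product. We show that it does not. For large alphabets, almost Lipschitz maps do not suffice either.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{The source of measure concentration}

For stationary finite-state processes, concentration of measure has only one source. An ergodic process has concentrated finite-dimensional distributions exactly when it is a factor of an i.i.d.\ process \cite{MS94,Shi96}. Austin's proof of the weak Pinsker property \cite{Aus18} depends on a relative form of this fact. It first decomposes a measure on a Hamming cube into concentrated pieces, with no dynamics involved. It then uses stationarity, through Ornstein theory, to turn concentration into independence.

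Austin asked whether the second step can also be carried out without dynamics. Let $A$ be a finite set, $d_n$ the normalized Hamming metric on $A^n$, $\dbar$ the associated transportation metric, and $\D$ Kullback--Leibler divergence. A measure $\mu$ on $A^n$ satisfies T$(\kappa,r)$ if
\[\dbar(\nu,\mu)\le \kappa^{-1}\D(\nu\,\|\,\mu)+r\quad\hbox{for all }\nu .\]
Question 5.5 of \cite{Aus18} asks whether a measure satisfying T$(\kappa n,r)$ must lie within $\eps$ of the image of a product measure under an $L$-Lipschitz map $B^\ell\to A^n$. Here $B$ is any finite set, $n/L\le\ell\le Ln$, and $L$ may depend on $\kappa$, $r$ and $\eps$ but not on $n$. The case of interest is that in which $r$ is small compared with $\eps$.

There is a parallel problem in Euclidean space: which measures are images of the standard Gaussian measure $\gamma_n$ under maps with a dimension-free Lipschitz constant? Caffarelli's contraction theorem \cite{Caf00} gives such a map for uniformly log-concave measures. Further classes are treated in \cite{KM12,MSh24,FMS24}, under assumptions such as convexity or a controlled perturbation of a convex potential. Those assumptions are far from necessary.

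This paper solves the Euclidean problem at the level of accuracy in Austin's question, and then answers that question.

\subsection*{A converse to the Gaussian logarithmic Sobolev inequality}

Write $\Ent_\mu(f)=\int f\log f\,\dd\mu-\int f\,\dd\mu\cdot\log\int f\,\dd\mu$. A probability measure $\mu$ on $\R^n$ satisfies $\LS(K,\Sigma)$ if
\[\Ent_\mu(f^2)\le 2K^2\int|\nabla f|^2\,\dd\mu+\Sigma\int f^2\,\dd\mu\]
for all smooth $f$. The number $\Sigma\ge0$ is the \textbf{defect}, and $\LS(K)$ means $\LS(K,0)$. By Gross' inequality, any $K$-Lipschitz image of a standard Gaussian satisfies $\LS(K)$. Our first theorem says that, up to a small perturbation and a change of constant, there are no other examples. Let $\W$ be the quadratic Wasserstein distance.

\vspace{7pt}
\noindent\textbf{Theorem A.}\quad\emph{For every $\eps>0$ there is an $L$ with the following property. If $n\ge1$ and $\mu$ is a probability measure on $\R^n$ satisfying $\LS(K)$, then there is an $LK$-Lipschitz map $F:\R^n\to\R^n$ such that
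\[\W(\mu,F_\ast\gamma_n)\le\eps K\sqrt n .\]}

The scale $K\sqrt n$ is that of the Gaussian $\mathrm N(0,K^2I)$ itself, so the conclusion is an error of $\eps K$ per coordinate. Already when $n=1$, the error cannot be removed and $L$ cannot be chosen independently of $\eps$: see Section~\ref{sec:last}.

A measure that falls into many separated clusters satisfies only a defective inequality. An average of $m$ different $K$-Lipschitz images of Gaussians satisfies $\LS(K,\log m)$. This too has a converse.

\vspace{7pt}
\noindent\textbf{Theorem B.}\quad\emph{For every $\eps>0$ there is an $L$ such that the following holds for all sufficiently large $n$. Let $\mu$ be supported in the ball of radius $K\sqrt n$ about the origin and satisfy $\LS(K,\Sigma)$. Then there are $LK$-Lipschitz maps $F_1,\dots,F_m:\R^n\to\R^n$ such that
\[m\le\e^{\Sigma+\eps n}\quad\hbox{and}\quad\W\Big(\mu,\ \frac1m\sum_{j=1}^m(F_j)_\ast\gamma_n\Big)\le\eps K\sqrt n .\]}

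Theorem B resembles \cite[Theorem B]{Aus18}, although the hypotheses differ and neither result implies the other. There the summands are known to be concentrated. Here they are generated by independent noise, as the Bernoulli factor is in a weak Pinsker splitting, and their number is determined to exponential order (Corollary~\ref{cor:rates}).

\subsection*{Finite alphabets}

Call $F:B^\ell\to A^n$ \textbf{$\eps$-almost $L$-Lipschitz} if $d_n(F(w),F(w'))\le Ld_\ell(w,w')+\eps$ for all $w,w'$. Maps of this kind are the finitary counterparts of measurable factor maps. We embed $A^n$ into $\R^{|A|n}$ by replacing each letter with its indicator vector. A measure $\mu$ on $A^n$ satisfies \textbf{approximate tensorization} with constant $C$ if
\[\Ent_\mu(f)\le C\sum_{i=1}^n\int\Ent_{\mu(\cdot\,|\,a_{[n]\setminus i})}(f)\,\mu(\dd a)\quad\hbox{for all }f\ge0.\]
This is known for many spin systems; see, for instance, \cite{CLV21}.

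\vspace{7pt}
\noindent\textbf{Theorem C.}\quad\emph{Fix $A$, and let $\mu_n$ be a probability measure on $A^n$ for each $n$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is an $L$ such that, for all large $n$, $\mu_n$ lies within $\eps$ in $\dbar$ of an $\eps$-almost $L$-Lipschitz image of the uniform measure on $\{0,1\}^\ell$, for some $\ell\in[n,Ln]$.
\item[(ii)] For every $\eps>0$ there is a $K$ such that, for all large $n$, $\mu_n$ lies within $\eps\sqrt n$ in $\W$ of a measure on $\R^{|A|n}$ which satisfies $\LS(K)$.
\end{enumerate}
Both hold if the $\mu_n$ satisfy approximate tensorization with a common constant.}
\vspace{7pt}

Austin's question as posed has a negative answer, for two separate reasons.

\vspace{7pt}
\noindent\textbf{Theorem D.}\quad\emph{Let $L\ge1$. Below, $\nu$ is any product measure on any finite product space $B^\ell$ with $\ell\ge n/L$.
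\begin{enumerate}
\item[(a)] If $n$ is a large enough power of $2$, there is a measure $\mu$ on $\{-1,1\}^n$ which satisfies \emph{T}$(rn,r)$ for all $r>0$, and such that $\dbar(\mu,F_\ast\nu)>1/200$ for every $L$-Lipschitz $F$.
\item[(b)] There are $n$, $A$ and a measure $\mu$ on $A^n$ which satisfies \emph{T}$(r^6n/32,r)$ for all $r\in(0,1)$, and such that $\dbar(\mu,F_\ast\nu)\ge1/100$ for every $\frac1{100}$-almost $L$-Lipschitz $F$.
\end{enumerate}}

One case is left open. We do not know whether, for a \emph{fixed} alphabet, T-inequalities alone imply the conditions in Theorem C.

\subsection*{The method}

The obvious approach to Theorem A is to run the Langevin diffusion of a smoothed version of $\mu$ from a fixed, typical starting point. The inequality $\LS(K)$ makes it forget that point quickly. But its drift need not have a dimension-free Lipschitz constant. If we replace the drift by an approximation that does, the error may be amplified exponentially in that constant.

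We instead alternate between adding Gaussian noise and removing it by a Lipschitz map. Alternating noising and denoising is also the basis of the proximal sampler \cite{CCSW22}, where denoising is done by exact conditional sampling. Two features are different here. First, each denoising map is fitted to the \emph{current} distribution, so old errors are never amplified. Second, such a map exists whenever the Fisher information is nearly constant along a stretch of the heat flow, and a pigeonhole argument over scales supplies such a stretch. The number of steps is then bounded by a decrement argument, in the spirit of \cite[Section 6]{Aus18}. The recent paper \cite{DLSS26} works in the opposite direction, deriving functional inequalities from an approximate sampling process.

\subsection*{Outline of the rest of the paper}

Part I proves Theorems A and B. Section~\ref{sec:undo} constructs the denoising maps, and Section~\ref{sec:dec} contains the decrement argument. Part II deduces Theorem C, gives the two examples for Theorem D, and ends with some consequences and questions. The examples do not depend on Part I.

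\part{MEASURES ON EUCLIDEAN SPACE}

\section{Background on the heat flow}\label{sec:back}

Let $P_t\rho$ be the convolution of $\rho$ with $\mathrm N(0,tI)$. We identify measures with their densities when these exist. Write $\h$ for differential entropy, and put
\[\J(\rho)=\int|\nabla\log\rho|^2\,\dd\rho,\qquad\J(\rho\,\|\,\pi)=\int\Big|\nabla\log\frac\rho\pi\Big|^2\,\dd\rho .\]
The letters $G,G'$ denote standard Gaussian vectors, independent of everything else. All measures in Part I have subgaussian tails, and Fisher informations are used only for measures that have been convolved with a Gaussian.

We use the following standard facts; see \cite{AGS08,BGL14,Vil03}. The operator $P_t$ does not increase $\W$ or $\D$. The function $t\mapsto\J(P_t\rho)$ is finite and non-increasing for $t>0$. For $0<s<t$,
\begin{equation}\label{eq:heat}
\h(P_t\rho)-\h(P_s\rho)=\frac12\int_s^t\J(P_v\rho)\,\dd v,\qquad\W(P_s\rho,P_t\rho)\le\frac12\int_s^t\sqrt{\J(P_v\rho)}\,\dd v .
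\end{equation}
Displacement concavity of entropy gives the HWI inequality
\begin{equation}\label{eq:HWI}
\h(\beta)-\h(\alpha)\le\W(\alpha,\beta)\sqrt{\J(\alpha)} .
\end{equation}
If $\D(\rho\,\|\,\pi)<\infty$, then the relative de Bruijn identity \cite{Ver10} states that
\begin{equation}\label{eq:dB}
\D(\rho\,\|\,\pi)-\D(P_t\rho\,\|\,P_t\pi)=\frac12\int_0^t\J(P_v\rho\,\|\,P_v\pi)\,\dd v .
\end{equation}

If $\mu$ satisfies $\LS(K,\Sigma)$, then its $L$-Lipschitz images satisfy $\LS(LK,\Sigma)$. If $\mu$ satisfies $\LS(1,\Sigma)$, then subadditivity of $\Ent$ on a product space, applied to $f(x+y)$, shows that $P_u\mu$ satisfies $\LS(\sqrt{1+u},\Sigma)$. Thus
\begin{equation}\label{eq:LSu}
\D(\rho\,\|\,P_u\mu)\le\frac{1+u}2\J(\rho\,\|\,P_u\mu)+\Sigma .
\end{equation}
A measure satisfying $\LS(K)$ has subgaussian tails and total variance at most $K^2n$. By the Otto--Villani theorem \cite{OV00}, it also satisfies
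\begin{equation}\label{eq:T2}
\W(\rho,\mu)^2\le2K^2\D(\rho\,\|\,\mu)\quad\hbox{for all }\rho .
\end{equation}

The next lemma is a form of the shifted composition rule of \cite{AC23}. It converts an error in $\W$ into an error in $\D$.

\begin{lem}\label{lem:shift}
For any $\alpha,\beta,\pi$ and $t>0$,
\[\D(P_t\alpha\,\|\,P_t\pi)\le\D(\beta\,\|\,\pi)+\frac{\W(\alpha,\beta)^2}{2t}.\]
\end{lem}

\begin{proof}
Let $(U,V)$ be an optimal coupling of $\alpha$ and $\beta$, and let $V'$ have law $\pi$. Compare the laws of $(V,U+\sqrt tG)$ and $(V',V'+\sqrt tG)$. By the chain rule and convexity, their divergence is at most $\D(\beta\,\|\,\pi)+\E|U-V|^2/2t$. Now project to the second coordinate.
\end{proof}

Our construction consumes a bounded number of Gaussian vectors. They can all be simulated from one.

\begin{lem}\label{lem:curve}
Given $N\in\mathbb N$ and $\theta>0$, there is a $\Lambda$ such that for every $n$ some $\Lambda$-Lipschitz map $C:\R^n\to\R^{Nn}$ satisfies $\W(C_\ast\gamma_n,\gamma_{Nn})\le\theta\sqrt n$.
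\end{lem}

\begin{proof}
For $n=1$, approximate $\gamma_N$ by a finitely supported measure. That measure is the image of $\gamma_1$ under a step function, and we replace the jumps by short linear pieces. For general $n$, apply this map to each coordinate.
\end{proof}

\section{Undoing the heat flow}\label{sec:undo}

Along a Wasserstein geodesic, the transport from an interior point to an endpoint is Lipschitz. We need a version of this for curves that are only nearly geodesic.

\begin{lem}\label{lem:mid}
Suppose that $\W(\alpha,\nu)\le\ell/2$ and $\W(\nu,\beta)\le\ell/2$. Then there is a $2$-Lipschitz map $T:\R^n\to\R^n$ such that
\[\W(T_\ast\nu,\alpha)\le2\sqrt{\ell^2-\W(\alpha,\beta)^2}.\]
\end{lem}

\begin{proof}
Let $\Delta=\ell^2-\W(\alpha,\beta)^2$. Glue optimal couplings to obtain $(U,Y,V)$ with laws $\alpha,\nu,\beta$ and with $\E|U-Y|^2$ and $\E|Y-V|^2$ both at most $\ell^2/4$. By the parallelogram law,
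\[\E|U+V-2Y|^2+\E|U-V|^2\le\ell^2 .\]
Hence $\E|U+V-2Y|^2\le\Delta$ and $\E|U-V|^2\le\W(\alpha,\beta)^2+\Delta$.

By Kantorovich duality \cite[Chapter 2]{Vil03}, there is a proper, lower semicontinuous, convex function $\varphi$ such that $\int\varphi\,\dd\alpha+\int\varphi^\ast\,\dd\beta$ is the maximum of $\E\langle U',V'\rangle$ over couplings of $\alpha$ and $\beta$. Therefore
\begin{equation}\label{eq:gap}
\E\big[\varphi(U)+\varphi^\ast(V)-\langle U,V\rangle\big]=\tfrac12\big(\E|U-V|^2-\W(\alpha,\beta)^2\big)\le\Delta/2 .
\end{equation}

Let $R=(I+\partial\varphi)^{-1}$ be the proximal map of $\varphi$. It is defined on all of $\R^n$ and is $1$-Lipschitz. Given $u,v\in\R^n$, set $u'=R(u+v)$ and $v'=u+v-u'$. Then $v'\in\partial\varphi(u')$ and $u'\in\partial\varphi^\ast(v')$. Add the two subgradient inequalities and use $\varphi(u')+\varphi^\ast(v')=\langle u',v'\rangle$. This gives
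\[\varphi(u)+\varphi^\ast(v)-\langle u,v\rangle\ge-\langle u-u',v-v'\rangle=|u-R(u+v)|^2,\]
an inequality due to Carlier \cite{Car23}. With \eqref{eq:gap}, it yields $\E|U-R(U+V)|^2\le\Delta/2$. The map $T(y)=R(2y)$ therefore satisfies $\|U-T(Y)\|_{L^2}\le\sqrt{\Delta/2}+\sqrt\Delta$.
\end{proof}

\begin{cor}\label{cor:undo}
For any $\rho$ and $s,\tau>0$ there is a $2$-Lipschitz map $T$ such that
\[\W(T_\ast P_{s+\tau}\rho,\,P_s\rho)\le3\tau\sqrt{\J(P_s\rho)-\J(P_{s+2\tau}\rho)} .\]
\end{cor}

\begin{proof}
Let $\alpha,\nu,\beta$ be $P_s\rho$, $P_{s+\tau}\rho$, $P_{s+2\tau}\rho$. By \eqref{eq:heat}, Lemma~\ref{lem:mid} applies with $\ell=\tau\sqrt{\J(\alpha)}$. By \eqref{eq:HWI} and \eqref{eq:heat},
\[\W(\alpha,\beta)\sqrt{\J(\alpha)}\ge\h(\beta)-\h(\alpha)\ge\tau\J(\beta).\]
Hence
\[\ell^2-\W(\alpha,\beta)^2\le\tau^2\,\frac{\J(\alpha)^2-\J(\beta)^2}{\J(\alpha)}\le2\tau^2\big(\J(\alpha)-\J(\beta)\big).\qedhere\]
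\end{proof}

The error here is proportional to $\tau$, not $\sqrt\tau$. This allows us to compare it with the information lost in time $\tau$.

\section{The decrement argument}\label{sec:dec}

Theorems A and B both come from the following proposition. It provides a Lipschitz procedure which nearly preserves $\mu$ and retains little more than $\Sigma$ nats of information about its starting point.

\begin{prop}\label{prop:main}
For every $\delta\in(0,1/2]$ there is an $N$ with the following property. Let $\mu$ be a measure on $\R^n$ with subgaussian tails and total variance at most $n$, satisfying $\LS(1,\Sigma)$. Then there are $u\in[\delta,2\delta]$ and a measurable family of $5^N$-Lipschitz maps $F_x:\R^{(2N+1)n}\to\R^n$, $x\in\R^n$, such that the measures
\[q_x=(F_x)_\ast\gamma_{(2N+1)n}\quad\hbox{and}\quad q=\int q_x\,\mu(\dd x)\]
satisfy
\begin{enumerate}
\item[(a)] $\D(q\,\|\,P_u\mu)\le\delta n$ and $\W(q,P_u\mu)\le\delta\sqrt n$;
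\item[(b)] $\int\big(\D(q_x\,\|\,q)-\Sigma\big)_+\,\mu(\dd x)\le\delta n$;
\item[(c)] $\int\D(q_x\,\|\,q)\,\mu(\dd x)\le n/2\delta$.
\end{enumerate}
\end{prop}

The rest of this section proves it.

\subsection{States and moves}

A \textbf{state} consists of a family of measures $(q_x)$ and a number $u\ge\delta$. We always write $q=\int q_x\,\mu(\dd x)$. The initial state has $q_x=\mathrm N(x,\delta I)$ and $u=\delta$. All later states are reached by moves of two kinds, in which $t,t'\in(0,1]$ and $T$ is $2$-Lipschitz:
\[q_x\mapsto P_tq_x\qquad\hbox{and}\qquad q_x\mapsto P_{t'}T_\ast P_tq_x .\]
The same $t$, $t'$ and $T$ are used for every $x$, and each move comes with a new value of $u$.

A move uses at most two new Gaussian vectors. It changes a Lipschitz constant $\Lambda\ge1$ to at most $2(\Lambda+1)+1\le5\Lambda$. So after at most $N$ moves, the $q_x$ have the form required by the proposition.

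Initially, $\int\D(q_x\,\|\,q)\,\mu(\dd x)$ is the mutual information between $X\sim\mu$ and $X+\sqrt\delta G$. This is at most $n/2\delta$. By data processing, no move increases any of the divergences $\D(q_x\,\|\,q)$. Thus (c) holds for every state that we reach.

To a state we attach the quantities
\[\Gamma=\int\big(\D(q_x\,\|\,q)-\Sigma\big)_+\,\mu(\dd x),\qquad k=\D(q\,\|\,P_u\mu),\qquad w=\W(q,P_u\mu).\]
Let $\Gamma(t)$, $k(t)$, $w(t)$ be their values for the state $((P_tq_x),u+t)$. All three are non-increasing in $t$.

Our first lemma is the only place where $\LS(1,\Sigma)$ is used. It says that $\Gamma$ decays under the heat flow unless $k$ does.

\begin{lem}\label{lem:decay}
If $u\le1$, $k<\infty$ and $0<t\le1$, then
\[\Gamma-\Gamma(t)\ge\frac t6\big(\Gamma(t)-\sqrt k\big)-\big(k-k(t)\big).\]
\end{lem}

\begin{proof}
Let $S=\{x:\D(P_tq_x\,\|\,P_tq)>\Sigma\}$. By \eqref{eq:dB},
\begin{equation}\label{eq:decay1}
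\Gamma-\Gamma(t)\ge\frac12\int_0^t\int_S\J(P_vq_x\,\|\,P_vq)\,\mu(\dd x)\,\dd v .
\end{equation}
Fix $v\in(0,t)$, and write $\rho_x=P_vq_x$, $\rho=P_vq$ and $\pi=P_{u+v}\mu$. We have
\[\J(\rho_x\,\|\,\pi)\le2\J(\rho_x\,\|\,\rho)+2\int\Big|\nabla\log\frac\rho\pi\Big|^2\,\dd\rho_x .\]
Since $1+u+v\le3$, inequality \eqref{eq:LSu} gives $\J(\rho_x\,\|\,\pi)\ge\frac23(\D(\rho_x\,\|\,\pi)-\Sigma)$. Integrating over $S$, we obtain
\begin{equation}\label{eq:decay2}
\int_S\J(\rho_x\,\|\,\rho)\,\mu(\dd x)\ge\frac13\int_S\big(\D(\rho_x\,\|\,\pi)-\Sigma\big)\,\mu(\dd x)-\J(\rho\,\|\,\pi).
\end{equation}

Next, $\D(\rho_x\,\|\,\pi)=\D(\rho_x\,\|\,\rho)+\int\log(\rho/\pi)\,\dd\rho_x$. By Pinsker's inequality, the integral of the last term over $S$ is at least
\[-\int\Big(\log\frac\pi\rho\Big)_+\dd\rho\ \ge\ -\int(\pi-\rho)_+\ \ge\ -\sqrt k .\]
Also $\D(\rho_x\,\|\,\rho)\ge\D(P_tq_x\,\|\,P_tq)$. So the integral on the right of \eqref{eq:decay2} is at least $\Gamma(t)-\sqrt k$. Substitute into \eqref{eq:decay1}, and use \eqref{eq:dB} to integrate $\J(\rho\,\|\,\pi)$ over $v$.
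\end{proof}

If $k$ does not decay, then the Fisher information of $q$ is under control.

\begin{lem}\label{lem:fisher}
If $k\le n/4$ and $k-k(t)<tn/2$, then $\J(P_tq)\le8n/\delta$.
\end{lem}

\begin{proof}
By \eqref{eq:dB}, there is a $v\in(0,t)$ such that $\rho=P_vq$ and $\pi=P_{u+v}\mu$ satisfy $\J(\rho\,\|\,\pi)\le n$. With $a=u+v\ge\delta$ and $X\sim\mu$, we have
\[\sqrt a\,\nabla\log\pi(y)=-\E[G\,|\,X+\sqrt aG=y].\]
Jensen's inequality gives $\int\exp(a|\nabla\log\pi|^2/4)\,\dd\pi\le\E\e^{|G|^2/4}=2^{n/2}$. By the Gibbs variational principle,
\[\frac a4\int|\nabla\log\pi|^2\,\dd\rho\le\D(\rho\,\|\,\pi)+\frac n2\log2\le\frac{3n}4 .\]
Therefore $\J(P_tq)\le\J(\rho)\le2n+6n/\delta\le8n/\delta$.
\end{proof}

\subsection{The decrement}

Fix the following constants, which depend only on $\delta$:
\[\zeta=\frac\delta{24},\qquad M=\frac{48}{\delta^3},\qquad\eta=\frac\delta{600M},\qquad p=\Big\lceil\frac8{\delta\eta^2}\Big\rceil,\qquad\tau_j=\Big(\frac\eta3\Big)^{p-j}\quad(0\le j\le p).\]
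The \textbf{potential} of a state is
\[\Psi=\Gamma+M(k+w\sqrt n)+\delta^{-2}(u-\delta)n .\]
Each term is non-negative, and initially $\Psi=\Gamma\le n/2\delta$. Any state with $\Psi\le n/2\delta$ satisfies
\begin{equation}\label{eq:apriori}
u\le\frac{3\delta}2,\qquad k\le\frac{\delta^2n}{96},\qquad w\le\frac{\delta^2\sqrt n}{96}.
\end{equation}
In particular $u\le1$, $k\le n/4$ and $\sqrt k\le\delta n/2$.

\begin{lem}\label{lem:dec}
If $\Psi\le n/2\delta$ and $\Gamma>\delta n$, then some move decreases $\Psi$ by at least $\delta\tau_0n/60$.
\end{lem}

\begin{proof}
\emph{Case 1: $k-k(t)\ge\zeta tn$ for some $t\in[\tau_0,1]$.}\quad Move to the state $((P_tq_x),u+t)$. Neither $\Gamma$ nor $w$ increases. Since $M\zeta=2\delta^{-2}$, the potential decreases by at least $(M\zeta-\delta^{-2})tn\ge\tau_0n$.

\vspace{7pt}
\emph{Case 2: $k-k(t)<\zeta tn$ for all $t\in[\tau_0,1]$.}\quad Lemma~\ref{lem:fisher} gives $\J(P_{\tau_0}q)\le8n/\delta\le p\eta^2n$. Fisher information is non-negative and non-increasing along the heat flow, so for some $j<p$ we have
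\[\J(P_{\tau_j}q)-\J(P_{\tau_{j+1}}q)\le\eta^2n .\]
Put $\tau=\tau_{j+1}/3$, $s=\tau_j=\eta\tau$ and $t=s+\tau$. Then $s+2\tau\le\tau_{j+1}$, so Corollary~\ref{cor:undo} provides a $2$-Lipschitz $T$ with
\begin{equation}\label{eq:err}
\W(T_\ast P_tq,P_sq)\le3\eta\tau\sqrt n .
\end{equation}
Move to the state
\[q_x'=P_sT_\ast P_tq_x,\qquad u'=u+2s .\]
The noise added before applying $T$ has variance about $\tau$, but $u$ increases by only $2\eta\tau$. We now estimate the new values $\Gamma',k',w'$.

Rearranging Lemma~\ref{lem:decay} gives
\[\Big(1+\frac t6\Big)\big(\Gamma-\Gamma(t)\big)\ge\frac t6(\Gamma-\sqrt k)-\zeta tn\ge\frac{\delta tn}{24}.\]
By data processing, $\Gamma'\le\Gamma(t)\le\Gamma-\delta\tau n/30$.

Apply Lemma~\ref{lem:shift} at time $s$, with $\alpha=T_\ast P_tq$, $\beta=P_sq$ and $\pi=P_{u+s}\mu$. By \eqref{eq:err},
\[k'\le k(s)+\frac{9\eta^2\tau^2n}{2s}\le k+5\eta\tau n .\]
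By \eqref{eq:err} and the triangle inequality,
\[w'\le\W(T_\ast P_tq,P_{u+s}\mu)\le3\eta\tau\sqrt n+w(s)\le w+3\eta\tau\sqrt n .\]
Altogether, the potential decreases by at least
\[\frac{\delta\tau n}{30}-(8M+2\delta^{-2})\eta\tau n\ge\frac{\delta\tau n}{30}-10M\eta\tau n=\frac{\delta\tau n}{60}.\]
Since $\tau\ge\tau_0$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Starting from the initial state, apply Lemma~\ref{lem:dec} for as long as $\Gamma>\delta n$. The potential starts below $n/2\delta$ and stays non-negative, so this ends after at most $N=\lceil30/(\delta^2\tau_0)\rceil$ moves. The final state satisfies (b). It satisfies (a) by \eqref{eq:apriori}, and we have already checked (c).
\end{proof}

\section{Completed proofs of Theorems A and B}

By scaling we may take $K=1$ in both theorems. Then $\mu$ satisfies the hypotheses of Proposition~\ref{prop:main}. We apply it with a small $\delta$, to be chosen in terms of $\eps$, and put $\Lambda=5^N$. Note that $\W(P_u\mu,\mu)\le\sqrt{2\delta n}$.

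It is enough to find $\Lambda$-Lipschitz maps on $\R^{(2N+1)n}$ that achieve an error of $\eps\sqrt n/2$. Indeed, we can then precompose them with the map from Lemma~\ref{lem:curve}, taking $\theta=\eps/2\Lambda$.

\begin{proof}[Proof of Theorem A]
Here $\Sigma=0$, so (a) and (b) give
\[\int\D(q_x\,\|\,P_u\mu)\,\mu(\dd x)=\int\D(q_x\,\|\,q)\,\mu(\dd x)+\D(q\,\|\,P_u\mu)\le2\delta n .\]
Fix an $x$ with $\D(q_x\,\|\,P_u\mu)\le2\delta n$. Since $P_u\mu$ satisfies $\LS(\sqrt2)$, inequality \eqref{eq:T2} gives $\W(q_x,P_u\mu)\le\sqrt{8\delta n}$. Hence $\W(q_x,\mu)\le5\sqrt{\delta n}$, and we take $\delta$ small enough.
\end{proof}

For Theorem B we sample from the mixture $\int q_x\,\mu(\dd x)$, as in \cite{HV93} and \cite[Section 7.1]{Aus18}. The concentration of each $q_x$ lets us do so without loss in the exponent.

\begin{proof}[Proof of Theorem B]
\emph{Step 1: truncation.}\quad Let $D_x=\D(q_x\,\|\,q)$, and let $S$ be the set of $x$ such that
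\[D_x\le\min\{\Sigma+\sqrt\delta\,n,\ \delta^{-2}n\}.\]
By (b), (c) and Markov's inequality, $\mu(S)\ge1-2\sqrt\delta$. For $x\in S$ put
\[U_x=\{\log(\dd q_x/\dd q)\le D_x+\delta n\}.\]
The negative part of $\log(\dd q_x/\dd q)$ has $q_x$-integral at most $1$, so its positive part has integral at most $D_x+1$. If $n\ge2/\delta$, it follows that
\[q_x(U_x)\ge1-\frac{D_x+1}{D_x+\delta n}\ge\frac{\delta^3}4 .\]
Let $\widetilde q_x=q_x(\,\cdot\,|\,U_x)$. Then
\[\frac{\dd\widetilde q_x}{\dd q}\le b:=4\delta^{-3}\e^{\Sigma+2\sqrt\delta n}.\]
Since $q_x$ satisfies $\LS(\Lambda)$, inequality \eqref{eq:T2} gives
\[\W(\widetilde q_x,q_x)\le c_\delta:=\Lambda\sqrt{2\log(4/\delta^3)},\]
which does not depend on $n$.

\vspace{7pt}
\emph{Step 2: sampling.}\quad Let $m=\lceil b/\delta\rceil$, and choose $x_1,\dots,x_m$ independently from $\mu(\,\cdot\,|\,S)$. Let $q^S$ and $\widetilde q$ be the averages of $q_x$ and $\widetilde q_x$ under $\mu(\,\cdot\,|\,S)$. At each point, the density of $\frac1m\sum_j\widetilde q_{x_j}$ has mean $\widetilde q$ and variance at most $bq\widetilde q/m$. By the Cauchy--Schwarz inequality, its expected $L^1$ distance from $\widetilde q$ is at most $\sqrt{b/m}\le\sqrt\delta$. Fix a choice of the $x_j$ which achieves this bound.

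\vspace{7pt}
\emph{Step 3: conclusion.}\quad Consider the chain of measures
\[\frac1m\sum_jq_{x_j},\qquad\frac1m\sum_j\widetilde q_{x_j},\qquad\widetilde q,\qquad q^S,\qquad q,\qquad\mu .\]
The first and third links have length at most $c_\delta$ in $\W$, and the fifth has length at most $3\sqrt{\delta n}$. The second and fourth have length at most $2\sqrt\delta$ in total variation.

Push every measure forward by the nearest-point projection $\Pi$ onto the ball of radius $\sqrt n$. This fixes $\mu$ and increases none of these distances. Inside the ball, $\W^2$ is at most $4n$ times the total variation distance. Hence the maps $\Pi\circ F_{x_j}$ achieve an error of $O(\delta^{1/4})\sqrt n+2c_\delta$, with an absolute implied constant. Finally, $m\le\e^{\Sigma+3\sqrt\delta n}$ for large $n$. Take $\delta$ small and then $n$ large.
\end{proof}

\part{MEASURES ON HAMMING CUBES}

\section{Proof of Theorem C}

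Let $d=|A|n$. Under our embedding, $|a-a'|^2=2nd_n(a,a')$ for $a,a'\in A^n$.

\begin{proof}[Proof that (ii) implies (i)]
Given $\eps$, choose $\theta>0$ with $9|A|^2\theta<\eps$.

\vspace{7pt}
\emph{Step 1: coin tosses.}\quad By (ii) and Theorem A, for large $n$ there is a map $F:\R^d\to\R^d$ with $\W(F_\ast\gamma_d,\mu_n)\le2\theta\sqrt n$. Its Lipschitz constant is bounded independently of $n$. Approximate $\gamma_1$ closely in $\W$ by a function of $b$ fair coins, apply this function in each of the $d$ coordinates, and compose with $F$. With $\ell=bd$, this gives a map $H:\{0,1\}^\ell\to\R^d$ and a coupling of a uniform $W\in\{0,1\}^\ell$ with $X\sim\mu_n$ such that
\[|H(w)-H(w')|^2\le Cn\,d_\ell(w,w')\quad\hbox{and}\quad\E|H(W)-X|^2\le9\theta^2n .\]
The constants $b$ and $C$ do not depend on $n$.

\vspace{7pt}
\emph{Step 2: rounding.}\quad Order $A$. For $z\in\R^A$, let $p(z)$ be the nearest probability vector. For $\omega\in(0,1)$, let $R_\omega(z)$ be the first letter at which the cumulative sum of $p(z)$ reaches $\omega$. Then $R_\omega$ sends each indicator vector to its letter. If $\omega$ is uniform, then
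\[\PP\big(R_\omega(z)\ne R_\omega(z')\big)\le|A|^2|z-z'| .\]
Define a random map $R:\R^d\to A^n$ by using an independent $\omega$ in each of the $n$ positions. The expectation of $d_n(R(z),R(z'))$ is at most $|A|^2|z-z'|/\sqrt n$. By Markov's inequality, with probability at least $2/3$ the image of the uniform measure under $R\circ H$ is within $9|A|^2\theta<\eps$ of $\mu_n$.

Suppose that $d_\ell(w,w')\le\xi$. Then $nd_n(RH(w),RH(w'))$ is a sum of independent indicators, with mean at most $|A|^2\sqrt{C\xi}\,n$. It exceeds $\eps n$ with probability at most $(\e|A|^2\sqrt{C\xi}/\eps)^{\eps n}$. Since $\ell/n=b|A|$, we can fix $\xi>0$, independent of $n$, so that this is at most $8^{-\ell}$. There are at most $4^\ell$ pairs $w,w'$. So with probability at least $1/2$ the map $R\circ H$ is $\eps$-almost $\xi^{-1}$-Lipschitz. Some choice of $R$ has both properties.
\end{proof}

\begin{proof}[Proof that (i) implies (ii)]
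Let $F:\{0,1\}^\ell\to A^n$ be given by (i), and let $\mathcal N$ be a maximal $(\eps/L)$-separated subset of $\{0,1\}^\ell$. On $\mathcal N$ the map $F$ is $2L$-Lipschitz for the Hamming metrics. It is therefore $\Lambda$-Lipschitz for the Euclidean metrics, where $\Lambda=2\sqrt{Ln/\ell}\le2\sqrt L$. By Kirszbraun's theorem, $F|\mathcal N$ has a $\Lambda$-Lipschitz extension $\widetilde F:\R^\ell\to\R^d$. Comparing with a nearest point of $\mathcal N$ shows that $|\widetilde F-F|\le4\sqrt{\eps n}$ on all of $\{0,1\}^\ell$.

Choose a Lipschitz function $\psi:\R\to[0,1]$ such that $\psi_\ast\gamma_1$ is within $\sqrt{\eps/L}$ of a fair coin in $\W$. Applying $\psi$ coordinatewise and then $\widetilde F$ sends $\gamma_\ell$ to a measure within $8\sqrt{\eps n}$ of $\mu_n$. This measure satisfies $\LS(K)$ with $K$ independent of $n$.
\end{proof}

\begin{proof}[Proof that approximate tensorization implies (ii)]
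Let $\mu$ satisfy approximate tensorization with constant $C$, and fix $t>0$. For every measure $\lambda$ supported in the unit ball of a Euclidean space, $P_t\lambda$ satisfies $\LS(K_t)$ with $K_t$ depending only on $t$ \cite{CCN21}.

For smooth $f>0$ on $\R^d$, put $\overline f(a)=\E f(a+\sqrt tG)$. By the chain rule for $\Ent$ and Gross' inequality,
\[\Ent_{P_t\mu}(f)\le\frac t2\int\frac{|\nabla f|^2}f\,\dd P_t\mu+\Ent_\mu(\overline f).\]
Fix $i$ and the letters $a_{[n]\setminus i}$, and let $\lambda$ be the conditional law of $a_i$. Let $g$ be the function on $\R^A$ obtained from $f$ by averaging over the Gaussian noise in the other positions. By Jensen's inequality,
\[\Ent_\lambda(\overline f)\le\Ent_{P_t\lambda}(g)\le\frac{K_t^2}2\int\frac{|\nabla g|^2}g\,\dd P_t\lambda .\]
By convexity, $|\nabla g|^2/g$ is at most the corresponding average of $|\nabla_if|^2/f$. Averaging over $a_{[n]\setminus i}$ and summing over $i$, we find that $P_t\mu$ satisfies $\LS(\sqrt{t+CK_t^2})$. Since $\W(P_t\mu,\mu)\le\sqrt{t|A|n}$, this proves (ii).
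\end{proof}

\section{Proof of Theorem D}

\subsection{Dense correlations}

The first example is a variant of Aaronson's forrelation distribution \cite{Aar10}. The obstruction is an $\ell^1$ bound on covariances, in the spirit of \cite{RT19}.

Let $n=2m$ be a power of $2$, and let $U$ be an orthogonal $m\times m$ matrix with entries $\pm m^{-1/2}$. Let $Z=(Z',Z'')$ be a centred Gaussian vector in which $Z'$ and $Z''$ are both standard and $\E Z_i''Z_j'=U_{ij}/2$. Its covariance has eigenvalues $1/2$ and $3/2$. Let $X$ be the vector of signs of $Z$, and let $\mu$ be its law.

\begin{proof}[Proof of Theorem D(a)]
\emph{Step 1: concentration.}\quad Write $Z=V+G/\sqrt2$, where $V$ is Gaussian with covariance at most $I$. Let $f$ be $1$-Lipschitz for $d_n$, and let $g(V)=\E[f(X)\,|\,V]$. Given $V$, the coordinates of $X$ are independent, so McDiarmid's bound gives
\[\E[\e^{tf(X)}\,|\,V]\le\e^{tg(V)+t^2/8n}.\]
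Each partial derivative of $g$ is at most $1/n$ in size, so $g$ is $n^{-1/2}$-Lipschitz. Gaussian concentration now gives $\E\e^{tf(X)}\le\e^{t\E f(X)+t^2/n}$. With $t=rn$, this is equivalent to T$(rn,r)$ by \cite[Proposition 5.6]{Aus18}.

\vspace{7pt}
\emph{Step 2: a test function.}\quad Let $\phi(x)=\langle x'',Ux'\rangle/m$. Since $\E X_i''X_j'=\frac2\pi\arcsin(U_{ij}/2)$, we have $\E\phi(X)\ge1/\pi$. For $x,y\in\{-1,1\}^n$,
\[|\phi(x)-\phi(y)|\le4\sqrt{d_n(x,y)} .\]

Let $W\sim\nu$ and $Y=F(W)$, with $F$ $L$-Lipschitz. Reveal $W$ one coordinate at a time, and let $\Delta_1,\dots,\Delta_\ell$ be the resulting martingale differences of $Y$. One input coordinate affects at most $Ln/\ell$ output coordinates, so $\|\Delta_a\|_1\le2Ln/\ell$. The covariance matrix of $Y$ is $\sum_a\E\Delta_a\Delta_a^{\mathsf T}$. Therefore
\[\sum_{i,j}|\mathrm{Cov}(Y_i,Y_j)|\le4L^2n^2/\ell\le4L^3n ,\]
and hence $\E\phi(Y)\le\phi(\E Y)+8L^3/\sqrt m$.

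Couple $X$ and $Y$ optimally, and let $\beta=\dbar(\mu,F_\ast\nu)$. Since $\E X=0$, we have $\phi(\E Y)\le|\E Y|^2/2m\le4\beta$. Thus
\[1/\pi\le4\sqrt\beta+4\beta+8L^3/\sqrt m .\]
If $n$ is large, this forces $\beta>1/200$.
\end{proof}

\subsection{The rows of a random symmetric array}

Attach $Q$ independent fair signs to each pair $\{i,j\}\subseteq[n]$. Let the $i$th letter list all the signs attached to pairs that contain $i$. This defines a measure $\mu$ on $A^n$, where $A=\{-1,1\}^{Q(n-1)}$.

Each sign is read by two letters. For such families, concentration of sums is known from \cite{GLSS15}. We need it for all Lipschitz functions. The bounded differences method gives no bound uniform in $Q$, because there are too many signs.

\begin{prop}\label{prop:read2}
For all $n$, $Q$ and $r\in(0,1)$, the measure $\mu$ satisfies \emph{T}$(r^6n/32,r)$.
\end{prop}

\begin{proof}
Regard the signs as indexed by the edges of a multigraph on $[n]$, and order those edges. Let $\rho$ be any law on the signs, and let $D$ be its divergence from the uniform law. We construct a uniform $Y$ and a $Y'\sim\rho$, one edge at a time. Let $b_e$ be the conditional mean under $\rho$ of the sign at $e$, given that the earlier signs are those of $Y'$. The chain rule and Pinsker's inequality will give $\sum_e\E b_e^2\le2D$.

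\vspace{7pt}
\emph{Step 1: the coupling.}\quad We maintain a hidden set $S\subseteq[n]$, which initially contains each vertex independently with probability $r$. At the edge $e$, let $p_e$ be the conditional probability that both endpoints lie in $S$, given the earlier signs of $Y'$. If $p_e<r^2/2$, we \emph{refresh} $S$ by deciding the membership of those two vertices afresh, and update $p_e$ to $r^2$. Now $p_e\ge r^2/2$ in all cases.

Let $Y_e$ be a new fair sign, and define $Y_e'$ as follows.
\begin{itemize}
\item If $|b_e|>r^2/2$, call $e$ \emph{large}, and draw $Y_e'$ afresh with mean $b_e$.
\item Otherwise, if both endpoints lie in $S$, draw $Y_e'$ afresh with mean $b_e/p_e$.
\item Otherwise, put $Y_e'=Y_e$.
\end{itemize}
The conditional mean of $Y_e'$ given the earlier signs of $Y'$ is $b_e$. So $Y'\sim\rho$, while $Y$ is uniform. A letter can differ between $Y$ and $Y'$ only if its vertex lies in the initial set $S$, in a refreshed pair, or on a large edge. The expected number of large edges is at most $8D/r^4$.

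\vspace{7pt}
\emph{Step 2: counting refreshes.}\quad Track the divergence of the conditional law of $S$, given the signs of $Y'$ so far, from its initial product law. This starts at zero and is non-negative.

Revealing $Y_e'$ increases its expectation by the conditional mutual information between $S$ and $Y_e'$. That is zero at a large edge. At any other edge it is at most $p_e(b_e/p_e)^2\le2b_e^2/r^2$, because a sign of mean $c$ has divergence at most $c^2$ from a fair sign. So the total expected increase is at most $4D/r^2$.

Divergence from a product measure is superadditive over disjoint sets of coordinates. A refresh therefore decreases it by at least the divergence of the marginal on the refreshed pair. By Pinsker's inequality this is at least $2(r^2/2)^2$. Hence the expected number of refreshes is at most $8D/r^6$.

In total, the expected number of differing letters is at most $rn+32D/r^6$.
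\end{proof}

In the next proof we let $Q\to\infty$ with $n$ fixed. Conditioning on a combinatorial pattern then costs a negligible amount of entropy.

\begin{proof}[Proof of Theorem D(b)]
Let $\eps=1/100$, $s=\lceil2L/\eps\rceil$ and $m=s^2$, and fix $n\ge Lm$. Suppose that $F$ is $\eps$-almost $L$-Lipschitz and that $\dbar(\mu,F_\ast\nu)<\eps$. We show that $Q$ is bounded in terms of $n$ and $m$.

\vspace{7pt}
\emph{Step 1: a pattern.}\quad Since $\ell\ge m$, we may divide the coordinates of $W\sim\nu$ into independent groups $W_1,\dots,W_m$, each of size at most $2\ell/m$. Put $X=F(W)$. Couple $W$ with $X^0\sim\mu$ so that, with probability at least $1/2$, the set $I=\{i:X_i=X_i^0\}$ has at least $(1-2\eps)n$ elements.

Consider sets $R\subseteq[m]$ with $|R|\le s$. Say that $R$ \emph{fixes} $i$ at $w$ if
\[\PP\big(X_i=F(w)_i\,\big|\,W_{[m]\setminus R}=w_{[m]\setminus R}\big)\ge1/2 .\]
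Changing the groups in $R$ changes at most $2\eps n$ letters. So at every $w$ of positive probability, $R$ fixes all but at most $4\eps n$ indices.

The \emph{pattern} consists of $I$ and the list of pairs $(R,i)$ such that $R$ fixes $i$ at $W$. The number of patterns depends only on $n$ and $m$. So some pattern with $|I|\ge(1-2\eps)n$ has probability at least $\e^{-C}$, where $C=C(n,m)$. Condition on it. All entropies below refer to this conditioned measure.

\vspace{7pt}
\emph{Step 2: an intersecting family.}\quad The conditioned law of $W$ has divergence at most $C$ from a product measure, so $\sum_a\HH(W_a)-\HH(W)\le C$. Hence, for $J,J'\subseteq[m]$, the mutual information of $W_J$ and $W_{J'}$ given $W_{J\cap J'}$ is at most $C$. It follows that any finite-valued random variable $Z$ satisfies
\begin{equation}\label{eq:meet}
\HH(Z\,|\,W_{J\cap J'})\le\HH(Z\,|\,W_J)+\HH(Z\,|\,W_{J'})+C .
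\end{equation}
If $R$ fixes $i$, then $X_i$ takes at most two values given $W_{[m]\setminus R}$. Let $J_i$ be the complement of the union of all $R$ that fix $i$. Repeated use of \eqref{eq:meet} gives
\[\HH(X_i\,|\,W_{J_i})\le C':=2^m(C+\log2).\]

For distinct $i,j\in I$, let $Z$ be the string of $Q$ signs attached to $\{i,j\}$ in $X^0$. It is a function of $X_i$, and also of $X_j$. Before conditioning it was uniform, so $\HH(Z)\ge Q\log2-C$. If $J_i\cap J_j$ is empty, then \eqref{eq:meet} gives $\HH(Z)\le2C'+C$. So, if $Q$ is large, the sets $J_i$ for $i\in I$ intersect pairwise.

\vspace{7pt}
\emph{Step 3: contradiction.}\quad If $R$ fixes $i$, then $R$ is disjoint from $J_i$. Thus each $R$ of size at most $s$ meets at most $4\eps n$ of the sets $J_i$. A random $s$-element subset of $[m]$ meets any given set of size greater than $s$ with probability at least $1-(1-1/s)^s>1/2$. Since $|I|/2>4\eps n$, some $i\in I$ has $|J_i|\le s$. But then $R=J_i$ meets at least $|I|-1>4\eps n$ of the sets $J_j$, which is impossible.

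For large $Q$, therefore, no such $F$ exists. Proposition~\ref{prop:read2} completes the proof.
\end{proof}

\section{Some consequences and open questions}\label{sec:last}

Theorem B and its converse identify two notions of complexity for an arbitrary sequence of measures. Let $\mu_n$ be supported in the ball of radius $\sqrt n$ in $\R^n$. Let $m_n(\eps,L)$ be the least $m$ such that $\mu_n$ lies within $\eps\sqrt n$ of an average of $m$ $L$-Lipschitz images of $\gamma_n$. Let $\Sigma_n(\eps,K)$ be the infimum of those $\Sigma$ such that some measure within $\eps\sqrt n$ of $\mu_n$ satisfies $\LS(K,\Sigma)$.

\begin{cor}\label{cor:rates}
We have
\[\sup_{\eps>0}\,\inf_L\,\limsup_{n\to\infty}\frac{\log m_n(\eps,L)}n=\sup_{\eps>0}\,\inf_K\,\limsup_{n\to\infty}\frac{\Sigma_n(\eps,K)}n .\]
\end{cor}

\begin{proof}
If $\rho=\frac1m\sum_j\rho_j$, then the chain rule for $\Ent$ gives
\[\Ent_\rho(f^2)\le\frac1m\sum_j\Ent_{\rho_j}(f^2)+\log m\int f^2\,\dd\rho .\]
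Hence $\Sigma_n(\eps,L)\le\log m_n(\eps,L)$. For the reverse inequality we may assume that $K\ge1$. Project the approximating measure onto the ball. This preserves $\LS(K,\Sigma)$ and does not increase the distance to $\mu_n$. Now apply Theorem B with $\eps/K$ in place of $\eps$.
\end{proof}

\begin{rmk}
Theorem A cannot be made exact. The measure on $\R$ with density proportional to $|x|^{1/2}\e^{-x^2/2}$ satisfies a logarithmic Sobolev inequality, by the criterion of \cite{BG99}. It has median $0$ and gives mass $O(t^{3/2})$ to $[0,t]$. It therefore violates the Gaussian isoperimetric inequality with every constant. That inequality, with constant $L$, holds for $L$-Lipschitz images of Gaussians and passes to their weak limits. So $L$ must tend to infinity as $\eps\to0$.
\end{rmk}

Our proof gives a bound on $L$ which is doubly exponential in a power of $1/\eps$, mainly because of the pigeonhole argument in Lemma~\ref{lem:dec}.

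\begin{ques}
Can $L$ be taken polynomial in $1/\eps$ in Theorem A?
\end{ques}

Theorem D leaves one form of Austin's question standing.

\begin{ques}
Fix $A$. Suppose that for every $r>0$ there is a $\kappa>0$ such that $\mu_n$ satisfies \emph{T}$(\kappa n,r)$ for all large $n$. Must the conditions of Theorem C hold?
\end{ques}

Finally, our maps are not local, and they depend on a starting point $x$ sampled from $\mu$. So they do not by themselves produce factors of Bernoulli shifts, which was one motivation for the question in \cite{Aus18}. It would be interesting to know when the starting point can be dispensed with for a process indexed by a non-amenable group.

\begin{thebibliography}{99}

\bibitem{Aar10} S.~Aaronson. BQP and the polynomial hierarchy. In \emph{Proc.\ 42nd ACM Symposium on Theory of Computing}, 2010.

\bibitem{AC23} J.~M. Altschuler and S.~Chewi. Shifted composition I: Harnack and reverse transport inequalities. arXiv:2311.14520.

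\bibitem{AGS08} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, second edition, 2008.

\bibitem{Aus18} T.~Austin. Measure concentration and the weak Pinsker property. \emph{Publ.\ Math.\ IH\'ES} 128 (2018), 1--119.

\bibitem{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BG99} S.~G. Bobkov and F.~G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J.\ Funct.\ Anal.} 163 (1999), 1--28.

\bibitem{Caf00} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm.\ Math.\ Phys.} 214 (2000), 547--563.

\bibitem{Car23} G.~Carlier. Fenchel--Young inequality with a remainder and applications to convex duality and optimal transport. \emph{SIAM J.\ Optim.} 33 (2023).

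\bibitem{CCN21} H.-B. Chen, S.~Chewi and J.~Niles-Weed. Dimension-free log-Sobolev inequalities for mixture distributions. \emph{J.\ Funct.\ Anal.} 281 (2021).

\bibitem{CCSW22} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. In \emph{Proc.\ 35th Conference on Learning Theory}, 2022.

\bibitem{CLV21} Z.~Chen, K.~Liu and E.~Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. In \emph{Proc.\ 53rd ACM Symposium on Theory of Computing}, 2021.

\bibitem{DLSS26} E.~Davies, H.~Lee, J.~S. Sandhu and J.~Shi. Weak Poincar\'e inequalities via approximate stochastic localization: application to sampling the Sherrington--Kirkpatrick model. arXiv:2607.08160.

\bibitem{FMS24} M.~Fathi, D.~Mikulincer and Y.~Shenfeld. Transportation onto log-Lipschitz perturbations. \emph{Calc.\ Var.\ Partial Differential Equations} 63 (2024).

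\bibitem{GLSS15} D.~Gavinsky, S.~Lovett, M.~Saks and S.~Srinivasan. A tail bound for read-$k$ families of functions. \emph{Random Structures Algorithms} 47 (2015), 99--108.

\bibitem{HV93} T.~S. Han and S.~Verd\'u. Approximation theory of output statistics. \emph{IEEE Trans.\ Inform.\ Theory} 39 (1993), 752--772.

\bibitem{KM12} Y.-H. Kim and E.~Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math.\ Ann.} 354 (2012), 827--862.

\bibitem{MS94} K.~Marton and P.~C. Shields. The positive-divergence and blowing-up properties. \emph{Israel J.\ Math.} 86 (1994), 331--348.

\bibitem{MSh24} D.~Mikulincer and Y.~Shenfeld. The Brownian transport map. \emph{Probab.\ Theory Related Fields} 190 (2024).

\bibitem{OV00} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J.\ Funct.\ Anal.} 173 (2000), 361--400.

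\bibitem{RT19} R.~Raz and A.~Tal. Oracle separation of BQP and PH. In \emph{Proc.\ 51st ACM Symposium on Theory of Computing}, 2019.

\bibitem{Shi96} P.~C. Shields. \emph{The Ergodic Theory of Discrete Sample Paths}. American Mathematical Society, 1996.

\bibitem{Ver10} S.~Verd\'u. Mismatched estimation and relative entropy. \emph{IEEE Trans.\ Inform.\ Theory} 56 (2010), 3712--3720.

\bibitem{Vil03} C.~Villani. \emph{Topics in Optimal Transportation}. American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
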